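\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,stmaryrd}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{examp}[prop]{Example}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\lct}{lct}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\CC}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
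\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\kbar}{\overline{k}}
\newcommand{\semi}{\mathrm{ss}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\mex}{\widetilde{\alpha}}
\newcommand{\wtimes}{\mathbin{\widehat{\otimes}}}
\newcommand{\br}[1]{\llbracket #1\rrbracket}

\title[Singularities of local Galois deformation rings]{Singularities of local Galois deformation rings\\ for generalised reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the framed deformation ring of a mod $p$ Galois representation of a $p$-adic field with values in a generalised reductive group. We prove that its generic fibre is formally modelled on cones of quadrics and has rational singularities. We compute the minimal exponent at semisimple points and deduce optimal bounds for higher rationality and for the codimension of the singular locus. For a given root system the reduced special fibre is strongly F-regular for all but finitely many local fields, except in type $C$ at $p=2$, where we give counterexamples.
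\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a prime $p$ and a $p$-adic field $F$ with absolute Galois group $\Gamma_F$, and put $n=[F:\Qp]$. Coefficients are taken in a second $p$-adic field $L$, whose ring of integers, uniformiser and residue field are $\OO$, $\varpi$ and $k$. Let $G$ be a \emph{generalised reductive} $\OO$-group scheme in the sense of \cite{PQ}: it is smooth and affine, $G^0$ is reductive and $G/G^0$ is finite. The framed deformation ring $R^{\square}_{\rhobar}$ of a continuous representation $\rhobar:\Gamma_F\to G(k)$ classifies its continuous lifts to artinian local $\OO$-algebras with residue field $k$.

Pa\v{s}k\={u}nas and Quast \cite[Theorem 1.1]{PQ} proved that $R^{\square}_{\rhobar}$ is an $\OO$-flat complete intersection of relative dimension $(n+1)\dim G_k$ with normal generic fibre. The case $G=\GL_d$ is due to B\"ockle, Iyengar and Pa\v{s}k\={u}nas \cite{BIP}. Normality is deduced from regularity in codimension $n$, which \cite[Section 15]{PQ} improves to $2n-1$ in the absence of factors of type $A_1$. We sharpen this theorem without imposing any condition on $p$, $F$, $G$ or $\rhobar$.

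Let $\Phi$ be the root system of $G^0$. We suppose that $\Phi$ is non-empty, as otherwise the generic fibre is regular. Let $h^{\vee}$ be the least dual Coxeter number of an irreducible component of $\Phi$, and put
\[
w=[F:\Qp]\,(h^{\vee}-1).
\]

\begin{thm}[Corollary \ref{cor_main}, Example \ref{ex_sharp}]\label{intro_main}
The ring $R^{\square}_{\rhobar}[1/p]$ has rational singularities and is regular in codimension $2w$. At every closed point it is formally isomorphic to a variety with $(w-1)$-rational and $w$-Du Bois singularities. If $G$ is $\GL_d$ or a split adjoint group then, for every $F$, there is a $\rhobar$ for which none of these three numbers can be increased.
\end{thm}

For $E_8$, for instance, the bound $2n-1$ becomes $58n$. Theorem \ref{intro_main} follows from two results on individual points of the generic fibre. Let $K/L$ be finite, let $\rho:\Gamma_F\to G(K)$ be continuous and let $R^{\square}_{\rho}$ be its framed deformation ring over $K$. We call $\rho$ \emph{semisimple} if the Zariski closure of its image is reductive. In general, projection to a Levi factor of this closure yields a semisimplification $\rho^{\semi}$.

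\subsection{Cones of quadrics}
Cup product and Lie bracket define an affine cone
\[
C(\rho^{\semi})=\{x\in H^1(\Gamma_F,\ad\rho^{\semi}) : [x\cup x]=0\}.
\]

\begin{thm}[Theorem \ref{thm_model}]\label{intro_model}
The ring $R^{\square}_{\rho}$ is a power series ring over the completed local ring of $C(\rho^{\semi})$ at a $K$-point. This point is the vertex if $\rho$ is semisimple.
\end{thm}

This is an arithmetic counterpart of the theorem of Goldman--Millson \cite{GM} on compact K\"ahler manifolds. As Hain \cite{Hain} and Pridham \cite{Pr} do in that setting, we prove it by presenting the unipotent radical of the pro-algebraic completion. In place of Hodge theory we use local Tate duality and the successive approximation familiar from the classification of Demushkin groups \cite{La}.

\subsection{The minimal exponent}
Let $Y$ be a local complete intersection of codimension $s$ in a smooth complex variety. Chen, Dirks, Musta\c{t}\u{a} and Olano \cite{CDMO} attach to $y\in Y$ a minimal exponent $\mex_y(Y)$. The difference $e_y(Y)=\mex_y(Y)-s$ depends only on the germ of $Y$ up to smooth factors, and is infinite exactly at smooth points. Near $y$,
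\begin{equation}\label{eq_meaning}
Y\text{ is $j$-rational}\iff e_y(Y)>j,\qquad Y\text{ is $j$-Du Bois}\iff e_y(Y)\ge j,
\end{equation}
where $0$-rational means that $Y$ has rational singularities; see \cite[Theorem 1.3, Corollary 1.7]{CDMO}, \cite{CDM} and \cite{MP2}.

We embed $K$ in $\CC$ and let $e(\rho)$ be this invariant of $C(\rho^{\semi})$ at the point in Theorem \ref{intro_model}. By Artin approximation it depends only on $R^{\square}_{\rho}$. Let $\delta(\rho)$ be the least dimension of the adjoint orbit of a non-zero element $\xi\in\Lie G_{\overline K}$ satisfying
\[
\Ad(\rho(\sigma))\,\xi=\chi(\sigma)^{-1}\xi\quad\text{for all }\sigma\in\Gamma_F,
\]
where $\chi$ is the cyclotomic character. We put $\delta(\rho)=\infty$ if there is no such $\xi$.

\begin{thm}[Corollary \ref{cor_exponent}]\label{intro_exponent}
If $\rho$ is semisimple then
\[
e(\rho)=\tfrac12[F:\Qp]\,\delta(\rho).
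\]
For arbitrary $\rho$ we have $e(\rho)\ge e(\rho^{\semi})$ and $(\tfrac n2-\tfrac14)\delta(\rho)\le e(\rho)\le\tfrac n2\delta(\rho)$.
\end{thm}

For $G=\GL_d$ and $\rho$ semisimple the formula reads $e(\rho)=nr(d-r)$, where $r$ is the least dimension of an irreducible $\tau$ such that both $\tau$ and $\tau(1)$ occur in $\rho$.

Let $R^{\mathrm{ps}}_G$ be the deformation ring of the $G$-pseudocharacter of $\rhobar$. Its reduced generic fibre is shown to be normal in \cite{PQ}.

\begin{cor}[Corollary \ref{cor_ps}]\label{intro_ps}
The ring $(R^{\mathrm{ps}}_G[1/p])^{\red}$ has rational singularities, and so is Cohen--Macaulay. The ring $R^{\square}_{\rhobar}[1/p]$ is locally factorial if $F\ne\Qp$ or if $\Phi$ has no component of type $A_1$.
\end{cor}

\subsection{The special fibre}
Suppose that $\OO$ is large enough and that the derived group of $G^0$ has \'etale fundamental group. Then $(R^{\square}_{\rhobar}/\varpi)^{\red}$ is the special fibre of every irreducible component of $R^{\square}_{\rhobar}$, and it is normal \cite[Theorem 1.3]{PQ}. Theorem \ref{intro_main} suggests that this ring might be strongly F-regular for every $G$. This is false, but close to the truth. We say that $p$ is \emph{exceptional} for $\Phi$ if $p=2$ and $\Phi$ has a component of type $C_m$ with $m\ge1$; this includes $A_1$ and $B_2$.

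\begin{thm}[Corollary \ref{cor_Freg}, Proposition \ref{prop_Sp}]\label{intro_special}
Fix a root system $\Phi$.
\begin{enumerate}
\item There is a finite set of pairs $(p,F)$ outside which the following holds. If $p$ is not exceptional for $\Phi$ then $(R^{\square}_{\rhobar}/\varpi)^{\red}$ is strongly F-regular, for every $G$ with root system $\Phi$ and every $\rhobar$.
\item If $p=2$, $G=\Sp_{2m}$ and $\rhobar$ is trivial then, for every $F$, the ring $R^{\square}_{\rhobar}/\varpi$ is reduced but not F-pure.
\end{enumerate}
\end{thm}

Part (1) makes no assumption on the fundamental group. Two questions remain open here. Our finite set is not effective, and we do not know whether its members are really exceptions. We also do not know whether $e(\rho)=\frac n2\delta(\rho)$ at all non-semisimple points.

\subsection{Bounding the minimal exponent}
The closest precedents for Theorem \ref{intro_main} concern surface groups. Rational singularities of their representation varieties were obtained by Aizenbud--Avni \cite{AA} in large genus, and in genus at least $2$ by Budur \cite{Bu} for $\GL_d$ and by Herbig--Schwarz--Seaton \cite{HSS} for reductive groups. In the analogy $n$ corresponds to $2g-2$, so $\Qp$ lies below that range. Moreover, the cyclotomic twist in Tate duality prevents our equations from being a moment map.

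We argue instead on the dual of the obstruction space. A non-zero $\xi$ in this dual gives a quadratic form on $H^1$. Its radical is the $H^1$ of the centraliser of $\xi$, and its rank is given by the Euler characteristic formula. We split off this form by the Thom--Sebastiani theorem and repeat the step inside the centraliser. The resulting chains of subalgebras resemble the shadows of Avni--Klopsch--Onn--Voll \cite{AKOV}. A chain ending in $\fk$ contributes
\[
\tfrac n2\operatorname{codim}\fk-h^2(\Gamma_F,\fk/[\fk,\fk]),
\]
and $e(\rho)$ is at least the smallest contribution. At this point the twist helps: it grades the relevant Lie algebra by $\mathbb Z$, so that Vinberg's finiteness theorem for orbits applies. With it we show that, for a suitable first $\xi$, nothing is lost after the first step.

\subsection{Overview by section}
Section \ref{sec_model} proves Theorem \ref{intro_model}. Section \ref{sec_quadrics} treats minimal exponents of systems of quadrics, and Section \ref{sec_lie} proves the inequalities for subalgebras. These are combined in Section \ref{sec_generic}. Section \ref{sec_special} deals with the special fibre.

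\subsection{Notation}
We write $\Gamma=\Gamma_F$ and $h^i=\dim H^i$. If $N$ is a module over a group on which the character $\chi$ is defined, then $N_j$ denotes its $\chi^j$-eigenspace. Thus $N_0$ is the space of invariants. Reductive groups over a field need not be connected. We use local Tate duality and the formula $h^1(\Gamma,N)=n\dim N+h^0(\Gamma,N)+h^2(\Gamma,N)$ freely.

\section{The local model}\label{sec_model}

In this section we prove Theorem \ref{intro_model}. Let $\Pi$ be the Tannakian group of the category of continuous finite dimensional $K$-representations of $\Gamma$. For a linear algebraic $K$-group $J$, continuous homomorphisms $\Gamma\to J(K)$ correspond to algebraic homomorphisms $\Pi\to J$. We fix a Levi decomposition $\Pi=\mathcal U\rtimes\HH$, with $\mathcal U$ pro-unipotent and $\HH$ pro-reductive \cite{HM}. Put $\fu=\Lie\mathcal U$ and $V=H_1(\fu)$.

All maps between pro-finite-dimensional $\HH$-modules are understood to be continuous. Such a module $N$ is the product of its isotypic components $N[M]$, with $M$ running over the simple modules, and surjections between such modules split.

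\begin{lem}\label{lem_omega}
We have $H_2(\fu)\cong K(1)$. Let $\omega\in V\wtimes V$ be the alternating tensor which is the image of a generator under the coproduct. For semisimple representations $M$ of $\Gamma$ there are natural identifications
\[
H^1(\Gamma,M)=\Hom_{\HH}(V,M),\qquad H^2(\Gamma,M)=M_1,
\]
under which $x\cup y=(x\otimes y)(\omega)$. Each $V[M]$ is finite dimensional, and $\omega$ is a sum of non-degenerate tensors $\omega_M\in V[M]\otimes V[M^*(1)]$.
\end{lem}

\begin{proof}
For any finite dimensional $M$, the restriction $H^i(\Pi,M)\to H^i(\Gamma,M)$ respects cup products and is bijective for $i\le1$. It is injective for $i=2$. Indeed, a class $c\in H^2(\Pi,M)$ dies in some finite dimensional $M'\supset M$, so it is the boundary of some $c'\in H^1(\Pi,M'/M)$. If $c$ vanishes on $\Gamma$ then $c'$ lifts to $H^1(\Gamma,M')=H^1(\Pi,M')$, so $c=0$.

For semisimple $M$ we have $H^i(\Pi,M)=\Hom_{\HH}(H_i(\fu),M)$. For simple $M$ the group $H^2(\Gamma,M)$ vanishes unless $M\cong K(1)$, in which case it is a line. Hence $H_2(\fu)$ is $0$ or $K(1)$. It is not $0$, because the cup product of $H^1(\Gamma,K)$ and $H^1(\Gamma,K(1))$ is non-zero. This gives the identifications, once the second is suitably scaled. The last sentence expresses the finiteness of $H^1$ and Tate duality.
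\end{proof}

Let $\LL=\prod_{j\ge1}\LL^{(j)}$ be the free pro-nilpotent Lie algebra on $V$. For $t\in\LL\wtimes\LL$ we write $[t]$ for its image under the bracket.

\begin{prop}\label{prop_present}
There is an $\HH$-equivariant isomorphism $\LL/([\omega])\cong\fu$ inducing the identity on $V$.
\end{prop}

\begin{proof}
An equivariant section $V\to\fu$ gives a surjection $\LL\to\fu$. By Hopf's formula its kernel $\mathfrak r$ satisfies $\mathfrak r/[\LL,\mathfrak r]=H_2(\fu)$. So $\mathfrak r$ is generated as a closed ideal by a $\chi$-eigenvector $r$, and we may take the quadratic term of $r$ to be $[\omega]$.

Suppose that $r=[\omega]+r_{j+1}+\cdots$ with $r_{j+1}\in\LL^{(j+1)}$ and $j\ge2$. The bracket maps $V\wtimes\LL^{(j)}$ onto $\LL^{(j+1)}$, so $r_{j+1}=[t]$ for a $\chi$-eigenvector $t$. The components of $t$ lie in the spaces $V[M]\otimes\LL^{(j)}[M^*(1)]$. As $\omega_M$ is non-degenerate, each of them equals $(1\otimes D_M)\omega_M$ for a unique equivariant map $D_M:V[M^*(1)]\to\LL^{(j)}[M^*(1)]$. The product $D:V\to\LL^{(j)}$ of these maps is continuous.

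Since $\omega$ is alternating, $[(D\otimes1)\omega]=[(1\otimes D)\omega]=r_{j+1}$. Hence the equivariant automorphism $v\mapsto v-\frac12Dv$ of $\LL$ removes the term of degree $j+1$ from $r$. The composite of these automorphisms over all $j$ converges, and it carries $r$ to $[\omega]$.
\end{proof}

We fix such an isomorphism. Extend $\rho$ to $\Pi\to G_K$. Its restriction to $\HH$, composed with $\Gamma\to\HH(K)$, is a semisimplification $\rho^{\semi}$. The restriction of its differential to $V$ is an element $x\in H^1(\Gamma,\ad\rho^{\semi})$ with $[x\cup x]=0$. If $\rho$ is semisimple then it kills $\mathcal U$, so $\rho=\rho^{\semi}$ and $x=0$.

\begin{thm}\label{thm_model}
We have $R^{\square}_{\rho}\cong\widehat{\OO}_{C(\rho^{\semi}),x}\br{t_1,\dots,t_b}$, where $b=\dim G_K-h^0(\Gamma,\ad\rho^{\semi})$.
\end{thm}

\begin{proof}
Write $\fg=\Lie G_K=\fg^{\HH}\oplus N$. Let $A$ be an artinian local $K$-algebra with residue field $K$. A lift of $\rho$ to $A$ is the same as a lift of $\Pi\to G_K$ to the Weil restriction of $G_A$ to $K$.

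Since $\HH$ is pro-reductive, the restriction of a lift to $\HH$ is conjugate to the constant lift under $\exp(\fg\otimes\fm_A)$. The constant lift has stabiliser $\exp(\fg^{\HH}\otimes\fm_A)$. So there is a unique conjugating element in $\exp(N\otimes\fm_A)$, and it accounts for the variables $t_i$.

A lift which is constant on $\HH$ is determined by an element $y\in\Hom_{\HH}(V,\fg)\otimes A$ lifting $x$. Conversely, any such $y$ takes values in $d\rho(\fu)+\fg\otimes\fm_A$, which is the Lie algebra of a unipotent group normalised by $\HH$. It therefore extends to $\LL$. By Proposition \ref{prop_present} it integrates to an equivariant homomorphism on $\mathcal U$ if and only if it kills $[\omega]$, that is, if and only if $[y\cup y]=0$.
\end{proof}

\section{Systems of quadrics}\label{sec_quadrics}

In this section we work over $\CC$. Let $g\ne0$ be a function on a smooth variety vanishing at $y$. Its minimal exponent $\mex_y(g)$ is the negative of the largest root of the reduced local Bernstein--Sato polynomial. It is a local analytic invariant, takes finitely many values as $y$ varies, and is infinite when $dg(y)\ne0$.

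Let $f:X\to W$ be a morphism from a smooth variety to a vector space of dimension $s$, with $f(x)=0$. We put
\[
g_f:X\times W^*\to\CC,\quad g_f(y,\xi)=\xi(f(y)),\qquad\beta_x(f)=\min_{\xi\ne0}\mex_{(x,\xi)}(g_f).
\]
We write $\lct_x(f)$ for the log canonical threshold of the ideal generated by the components of $f$. Both $\lct$ and $\mex$ of the zero map are taken to be $0$. We need the following facts.
\begin{itemize}
\item[(M1)] The minimal exponent does not increase under restriction to a smooth subvariety. It is lower semicontinuous in families of pointed hypersurfaces \cite[Theorem E]{MP1}.
\item[(M2)] Adding a sum of $r$ squares of new variables increases it by $r/2$ \cite{Sa}.
\item[(M3)] We have $\mex_{(x,0)}(g_f)=\lct_x(f)$ \cite{Mus}.
\item[(M4)] If $Y=f^{-1}(0)$ has pure codimension $s$, then $\mex_x(Y)=\beta_x(f)$ and $\lct_x(f)=\min(s,\beta_x(f))$ \cite[Section 1, Theorem 1.1]{CDMO}.
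\end{itemize}
The last two are stated globally in the references. The local versions follow on shrinking $X$, by semicontinuity and the homogeneity of $g_f$ in $\xi$.

\begin{lem}\label{lem_cone}
For any $f$ we have $\lct_x(f)\ge\min(s,\beta_x(f))$.
\end{lem}

\begin{proof}
Let $f_1,\dots,f_s$ be the components of $f$, and consider $f^{(m)}=(f_i+z_i^m)_i$ on $X\times\mathbb A^s$. Its zero scheme is finite over $X$, so has pure codimension $s$. Restricting to $z=0$ shows that $\beta_{(x,0)}(f^{(m)})\ge\beta_x(f)$. By (M4),
\[
\min(s,\beta_x(f))\le\lct_{(x,0)}(f^{(m)})\le\lct_{(x,0)}(f,z_1^m,\dots,z_s^m)=\lct_x(f)+s/m.
\]
Now let $m$ tend to infinity.
\end{proof}

\begin{lem}\label{lem_split}
Let $Q:E\to W$ be a quadratic map of vector spaces. Let $\xi\in W^*$ be such that $Q_\xi=\xi\circ Q$ is non-zero, and let $E'$ be the radical of $Q_\xi$. Then
\[
\mex_{(0,\xi)}(g_Q)\ge\tfrac12\dim E/E'+\lct_0(Q|_{E'}).
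\]
\end{lem}

\begin{proof}
Write $E=E''\oplus E'$. For $t\in\CC$ define a function on $E''\times E'\times W^*$ by
\[
g_t(y,z,\eta)=Q_\xi(y)+\eta(Q(ty+z)).
\]
Then $t^2g_t(y,z,\eta)=g_Q(ty+z,\xi+t^2\eta)$. So $\mex_0(g_t)=\mex_{(0,\xi)}(g_Q)$ for $t\ne0$, and by (M1) this is at least $\mex_0(g_0)$. By (M2) and (M3), $\mex_0(g_0)$ is the asserted bound.
\end{proof}

\begin{lem}\label{lem_upper}
Suppose that $g\ne0$, and that $g$ and $dg$ vanish on an irreducible subvariety $Z$ of codimension $c$. Then $\mex_y(g)\le c/2$ for all $y\in Z$.
\end{lem}

\begin{proof}
By (M1) we may take $y$ to be a general point. There $Z$ is cut out by local coordinates $y_1,\dots,y_c$, and $g\in(y_1,\dots,y_c)^2$. For general $t$ the function $g+t\sum y_i^2$ is analytically a sum of $c$ squares, by the Morse lemma with parameters. Apply (M1) again.
\end{proof}

\section{Subalgebras of graded Lie algebras}\label{sec_lie}

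Let $\fm$ be a complex reductive Lie algebra with a Cartan subalgebra $\ft$. Let $\lambda\in\ft$ be such that $\ad\lambda$ has integer eigenvalues, and let $\fm=\bigoplus_j\fm_j$ be the resulting grading. Let $T\subset M_0$ be the connected subgroups of the adjoint group corresponding to $\ft\subset\fm_0$. We write $X_\alpha$ for a root vector, and call $\alpha(\lambda)$ the degree of $\alpha$. The aim of this section is to bound
\[
a(\fa)=\dim(\fa/[\fa,\fa])_1
\]
for graded subalgebras $\fa$.

\begin{lem}\label{lem_vinberg}
Let $\fl\subset\fm_0$ be a subspace with the same image in $\End(\fm_1)$ as $\fm_0$. Let $\fb\subset\fl$ and $P\subset\fm_1$ be subspaces with $[\fb,P]\subset P$. Then $\dim P/[\fb,P]\le\dim\fl/\fb$.
\end{lem}

\begin{proof}
By Vinberg's theorem \cite{Vi}, $M_0$ has finitely many orbits on $\fm_1^*\cong\fm_{-1}$. One of them meets $N=[\fb,P]^{\perp}$ in a dense open subset. For $\eta$ in this subset, comparing tangent spaces gives $N\subset\fm_0\eta=\fl\eta$. On the other hand $\fb\eta\subset P^{\perp}$. Hence $\dim N/P^{\perp}\le\dim\fl\eta/\fb\eta\le\dim\fl/\fb$.
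\end{proof}

The graded subalgebras with given graded dimensions form a projective variety, on which $a$ is upper semicontinuous. The closure of a $T$-orbit in it contains a fixed point. So in the next two proofs we may assume that $\fa$ is $T$-stable. Then $a(\fa)=|A|$, where $A$ is the set of roots $\alpha$ of degree $1$ with $X_\alpha\in\fa\setminus[\fa,\fa]$. For $\alpha,\beta\in A$, the condition $X_\alpha\notin[\fa,\fa]$ forces the following:
\begin{itemize}
\item[(A1)] $\alpha$ vanishes on $\fa\cap\ft$;
\item[(A2)] $X_{-\alpha}\notin\fa$;
\item[(A3)] $X_{\alpha-\beta}\notin\fa$, if $\alpha-\beta$ is a root.
\end{itemize}

\begin{lem}\label{lem_basic}
Every graded subalgebra $\fa$ satisfies $a(\fa)\le\dim(\fm/\fa)_j$ for $j=0$ and for $j=-1$.
\end{lem}

\begin{proof}
For $j=0$ apply Lemma \ref{lem_vinberg} with $\fl=\fm_0$, $\fb=\fa_0$ and $P=\fa_1$. For $j=-1$ use (A2).
\end{proof}

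Fix a Borel subgroup of $M_0$ containing $T$. We call a non-zero $\xi\in\fm_{-1}$ \emph{extremal} if this subgroup stabilises $\CC\xi$. Let $\fm^{\xi}$ denote the centraliser of $\xi$.

\begin{prop}\label{prop_extremal}
Let $\xi$ be extremal and let $\fa\subset\fm^{\xi}$ be a graded subalgebra. Put $c_j=\dim(\fm^{\xi}/\fa)_j$. Then $a(\fa)\le c_0+c_{-1}$.
\end{prop}

\begin{proof}
We have $\xi=X_{-\gamma}$ for a root $\gamma$ of degree $1$. Thus $T$ normalises $\fm^{\xi}$, and we may indeed take $\fa$ to be $T$-stable. We first note that
\begin{equation}\label{eq_only}
-\gamma\text{ is the only root $\beta$ of degree $-1$ with }\langle\beta,\gamma^{\vee}\rangle=-2.
\end{equation}
Any other such $\beta$ would be longer than $\gamma$, and $\beta+\gamma$ would be a root of degree $0$. Then $\beta$ would be a weight of the irreducible $\fm_0$-module with highest weight $-\gamma$, which is impossible.

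The algebra $\fm^{\xi}$ is spanned by $\ker\gamma$ and the $X_\alpha$ for which $\alpha-\gamma$ is neither a root nor zero. These $\alpha$ satisfy $\langle\alpha,\gamma^{\vee}\rangle\le0$. If equality holds then the $\gamma$-string through $\alpha$ is $\{\alpha\}$, so $X_{-\alpha}\in\fm^{\xi}$ as well. By (A2), at most $c_{-1}$ elements of $A$ are orthogonal to $\gamma$. It remains to show that
\[
A'=\{\alpha\in A:\langle\alpha,\gamma^{\vee}\rangle<0\}
\]
has at most $c_0$ elements. Note that $-\gamma\notin A'$, as it has degree $-1$.

Suppose first that $\langle\alpha,\gamma^{\vee}\rangle$ takes a single value $-i$ on $A'$. Let $\fm'$ be the centraliser of $z=i\lambda+\gamma^{\vee}$. It is reductive and graded by $\lambda$, and $\fm'_1$ contains $X_\alpha$ for all $\alpha\in A'$. By \eqref{eq_only} we have $[\fm'_0,\xi]\subset\CC\xi$, while $[z,\xi]=-(i+2)\xi\ne0$. So $\fm'_0=\fl\oplus\CC z$ with $\fl=\fm'_0\cap\fm^{\xi}$. As $z$ is central in $\fm'$, Lemma \ref{lem_vinberg} applies to $\fm'$ with $\fb=\fa\cap\fl$ and $P=\fa\cap\fm'_1$. It gives $|A'|\le\dim\fl/\fb\le c_0$.

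This covers the case where $\gamma$ has maximal length in its irreducible component ($i=1$). It also covers short roots in type $B$ ($i=2$) and in type $G_2$ ($i=3$). In the latter case the value $-1$ does not occur, because it would make $\alpha-\gamma$ a root.

We are left with a short root $\gamma$ in type $C_m$, $m\ge3$, or $F_4$, with both values $-1$ and $-2$ occurring on $A'$. By (A1), the codimension of $\fa\cap\ft$ in $\ker\gamma$ is at least the rank of $A'$ modulo $\gamma$. So we are done whenever $A'$ is linearly independent modulo $\gamma$. We use the standard coordinates $\epsilon_j$ and put $\lambda_j=\epsilon_j(\lambda)$.

\emph{Type $C_m$.} We may take $\gamma=\epsilon_1+\epsilon_2$ and $-2\epsilon_2\in A'$. Then $\lambda_1=\frac32$ and $\lambda_2=-\frac12$. Any other element of $A'$ is of the form $-\epsilon_1\pm\epsilon_j$ with $\pm\lambda_j=\frac52$, or $-\epsilon_2\pm\epsilon_j$ with $\pm\lambda_j=\frac12$, for some $j\ge3$. Each $j$ occurs at most once, so $A'$ is independent modulo $\gamma$.

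\emph{Type $F_4$.} We may take $\gamma=\epsilon_1$. The integers $\lambda_2,\lambda_3,\lambda_4$ are non-zero by \eqref{eq_only}, and we may take them positive. The long roots in $A'$ have the form $\epsilon_j-\epsilon_1$ with $\lambda_j=2$, so we may assume that $\lambda_2=2$. The short ones have the form
\[
\tfrac12(-\epsilon_1+s_2\epsilon_2+s_3\epsilon_3+s_4\epsilon_4),\qquad s_j=\pm1,\quad s_3\lambda_3+s_4\lambda_4=3-2s_2.
\]
For each $s_2$ there is at most one solution. Since some solution exists, $\lambda_3+\lambda_4$ is odd, so $A'$ has at most two long roots. If it has only one short root then it is independent modulo $\gamma$.

If it has two then $\{\lambda_3,\lambda_4\}=\{2,3\}$, say $\lambda_3=2$. Modulo $\gamma$, the elements of $A'$ are then among
\[
\epsilon_2,\qquad\epsilon_3,\qquad\tfrac12(\epsilon_2-\epsilon_3+\epsilon_4),\qquad\tfrac12(-\epsilon_2+\epsilon_3+\epsilon_4).
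\]
Any three of these are independent. If all four occur then $\ker\gamma$ contributes $3$ to $c_0$. By (A3) the vector $X_{\epsilon_2-\epsilon_3}\in\fm^{\xi}$, which has degree $0$, contributes a further $1$.
\end{proof}

\section{The generic fibre}\label{sec_generic}

In this section we prove Theorems \ref{intro_main} and \ref{intro_exponent}. We isolate the properties of Galois cohomology which the argument needs, because Section \ref{sec_special} will apply it to a limit of mod $p$ representations.

\subsection{Duality data}

\begin{defi}\label{defi_datum}
A \emph{duality datum} of degree $n\ge1$ consists of
\begin{itemize}
\item a complex semisimple Lie algebra $\fg$, on which a reductive group $H$ acts by automorphisms;
\item a surjective character $\chi:H\to\Gm$;
\item a finite dimensional $H$-module $V$ and a non-degenerate alternating tensor $\omega\in(V\otimes V)_1$.
\end{itemize}
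Writing $E(N)=\Hom_H(V,N)$, we require that every submodule $N$ of $\fg$ satisfies
\begin{equation}\label{eq_euler}
\dim E(N)=n\dim N+\dim N_0+\dim N_1.
\end{equation}
The \emph{cone} $C$ of the datum is the zero scheme of $Q:E(\fg)\to\fg_1$, $Q(x)=[(x\otimes x)\omega]$.
\end{defi}

Fix a datum, and put $s=\dim\fg_1$ and $g=g_Q$. The Killing form $\kappa$ identifies $\fg_1^*$ with $\fg_{-1}$.

The algebra $\fm=\bigoplus_j\fg_j$ consists of the fixed points of the reductive group $\ker\chi$, so it is reductive. Its grading is inner. Indeed, $H$ has a central cocharacter on which $\chi$ is non-trivial, and the derivative of this cocharacter acts on $\fg$ through an element of $\fg_0$. So Section \ref{sec_lie} applies to $\fm$. The connected centraliser of $H$ in $\Aut(\fg)$ acts on $\fm$ through $M_0$. It also acts on $E(\fg)$, and $Q$ is equivariant.

We call an $H$-stable subalgebra $\fk\subset\fg$ \emph{balanced} if $\dim(\fg/\fk)_j=\dim(\fg/\fk)_{1-j}$ for all $j$. We put $a(\fk)=\dim(\fk/[\fk,\fk])_1$. For $\eta\in\fg_{-1}$ let $\fk^{\eta}$ be the radical of the form $B_\eta(u,v)=\kappa(\eta,[u,v])$ on $\fk$. In particular $\fg^{\eta}$ is the centraliser of $\eta$.

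\begin{lem}\label{lem_radical}
If $\fk$ is balanced then so is $\fk^{\eta}$. The restriction of $Q_\eta$ to $E(\fk)$ has radical $E(\fk^{\eta})$ and rank $n\dim\fk/\fk^{\eta}+2\dim(\fk/\fk^{\eta})_1$.
\end{lem}

\begin{proof}
The space $\fk^{\eta}$ is a subalgebra, being the stabiliser of a linear form on $\fk$. It is $H$-stable because $H$ scales $B_\eta$ by $\chi$. The form $B_\eta$ identifies $N=\fk/\fk^{\eta}$ with $N^*\otimes\chi$. Hence $\dim N_j=\dim N_{1-j}$, which proves the first claim.

Up to a factor $2$, the polar form of $Q_\eta$ is $B_\eta((x\otimes y)\omega)$. It factors through the surjection $E(\fk)\to E(N)$. On $E(N)$ it is the restriction to $H$-invariants of a non-degenerate invariant form on $V^*\otimes N$, so it is non-degenerate. The rank is given by \eqref{eq_euler}, since $N$ is isomorphic to a submodule of $\fg$.
\end{proof}

For non-zero $\xi\in\fg_{-1}$ put $d(\xi)=\dim\fg/\fg^{\xi}>0$ and
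\[
m(\xi)=\min\{\tfrac n2\dim\fg/\fk-a(\fk) : \fk\subset\fg^{\xi}\text{ balanced}\}.
\]

\begin{prop}\label{prop_recursion}
We have $\mex_{(0,\xi)}(g)\ge s+m(\xi)$.
\end{prop}

\begin{proof}
For balanced $\fk$ put $b(\fk)=\dim\fk_1-\frac n2\dim\fg/\fk+m(\xi)$. Lemma \ref{lem_radical} says that
\begin{equation}\label{eq_telescope}
b(\fk)=\tfrac12\operatorname{rank}(Q_\eta|_{E(\fk)})+b(\fk^{\eta}).
\end{equation}
We claim that $\lct_0(Q|_{E(\fk)})\ge b(\fk)$ for all balanced $\fk\subset\fg^{\xi}$, and argue by induction on $\dim\fk$.

View $Q|_{E(\fk)}$ as a map to $W=[\fk,\fk]_1$. By the definition of $m(\xi)$ we have $\dim W=\dim\fk_1-a(\fk)\ge b(\fk)$. This settles the case $W=0$. A non-zero element of $W^*$ is the restriction of some $\eta\in\fg_{-1}$, and then $\fk^{\eta}\ne\fk$. So Lemma \ref{lem_split}, the induction hypothesis and \eqref{eq_telescope} give $\beta_0(Q|_{E(\fk)})\ge b(\fk)$. The claim follows from Lemma \ref{lem_cone}.

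Finally, Lemma \ref{lem_split}, the claim for $\fg^{\xi}$ and \eqref{eq_telescope} give $\mex_{(0,\xi)}(g)\ge b(\fg)=s+m(\xi)$.
\end{proof}

\begin{lem}\label{lem_m}
We have $m(\xi)\ge(\frac n2-\frac14)d(\xi)$. If $\xi$ is extremal then $m(\xi)\ge\frac n2d(\xi)$.
\end{lem}

\begin{proof}
Let $\fk\subset\fg^{\xi}$ be balanced and put $\fa=\fk\cap\fm$. Then $\fa_j=\fk_j$ for all $j$, and $a(\fk)\le a(\fa)$. By Lemma \ref{lem_basic} and balancedness, $(\fg/\fk)_j$ has dimension at least $a(\fk)$ for each of $j=-1,0,1,2$. So $a(\fk)\le\frac14\dim\fg/\fk$, which gives the first bound.

Both $\fk$ and $\fg^{\xi}$ are balanced, so $c_j=\dim(\fg^{\xi}/\fk)_j$ satisfies $c_j=c_{1-j}$. If $\xi$ is extremal then Proposition \ref{prop_extremal} gives
\[
2a(\fk)\le c_{-1}+c_0+c_1+c_2\le\dim\fg^{\xi}/\fk.
\]
As $n\ge1$, the second bound follows.
\end{proof}

For $x\in C$ let $\delta(x)$ be the minimum of $d(\xi)$ over the non-zero $\xi\in\fg_{-1}$ with $x\in E(\fg^{\xi})$. It is $\infty$ if there are none.

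\begin{thm}\label{thm_cone}
The cone $C$ is a complete intersection of codimension $s$ with rational singularities, and the following hold:
\begin{enumerate}
\item $e_0(C)=\frac n2\delta(0)$;
\item $e_x(C)\ge e_0(C)$ and $(\frac n2-\frac14)\delta(x)\le e_x(C)\le\frac n2\delta(x)$ for all $x\in C$;
\item $C$ is regular in codimension $n\delta(0)$.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume that $s>0$. The function $\xi\mapsto\mex_{(0,\xi)}(g)$ attains its minimum on a closed $M_0$-stable subset of the projective space of lines in $\fg_{-1}$. By Borel's fixed point theorem it attains it at an extremal $\xi$. Proposition \ref{prop_recursion} and Lemma \ref{lem_m} therefore give
\begin{equation}\label{eq_beta}
\beta_0(Q)\ge s+\tfrac n2\delta(0).
\end{equation}
By Lemma \ref{lem_cone} we have $\lct_0(Q)\ge s$. The log canonical threshold is at most the codimension, so the cone $C$ is a complete intersection of codimension $s$. By (M4), $e_x(C)=\beta_x(Q)-s$ for all $x\in C$.

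By Lemma \ref{lem_radical}, the critical points of $g$ with $\xi\ne0$ form the set
\[
Z=\{(x,\xi) : \xi\ne0,\ x\in E(\fg^{\xi}),\ Q(x)=0\}.
\]
Only these points contribute to $\beta_x(Q)$. Scaling $x$ to $0$ shows that $\mex_{(x,\xi)}(g)\ge\mex_{(0,\xi)}(g)$. The lower bounds in (1) and (2) now follow from \eqref{eq_beta}, Proposition \ref{prop_recursion} and Lemma \ref{lem_m}. In particular $e_x(C)>0$, so the singularities are rational.

For the upper bounds let $(x,\xi)\in Z$, and put $c=\dim(\fg/\fg^{\xi})_0=\dim(\fg/\fg^{\xi})_1$. Consider the part of $Z$ lying over the orbit $M_0\xi$. The orbit has codimension $s-c$ in $\fg_{-1}$. Over a point $\eta$ of it, $E(\fg^{\eta})$ has codimension $nd(\xi)+2c$ in $E(\fg)$. On this subspace $Q$ takes values in $(\fg^{\eta})_1$, so it imposes $s-c$ equations. Hence every component of this part of $Z$ has codimension at most $2s+nd(\xi)$ in $E(\fg)\times\fg_{-1}$. Lemma \ref{lem_upper} gives $\mex_{(x,\xi)}(g)\le s+\frac n2d(\xi)$, which completes (1) and (2).

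Lemma \ref{lem_upper} and \eqref{eq_beta} also show that every component of $Z$ has codimension at least $2s+n\delta(0)$. Thus $\dim Z\le\dim C-n\delta(0)$. By the Jacobian criterion $Z$ maps onto the singular locus of $C$, and the fibres have positive dimension. This proves (3).
\end{proof}

\subsection{Consequences}
We return to Galois representations.

\begin{cor}\label{cor_exponent}
Theorem \ref{intro_exponent} holds, and $R^{\square}_{\rho}$ is regular in codimension $n\delta(\rho^{\semi})$.
\end{cor}

\begin{proof}
We use the notation of Section \ref{sec_model}. Let $\fg$ be the derived algebra of $\Lie G_K$, and let $H$ be the image of $\HH$ in $\Aut(\fg)\times\Gm$ under $(\Ad\rho^{\semi},\chi)$. It surjects onto $\Gm$ because $\chi$ has infinite order. Discard from $V$ and $\omega$ the isotypic components which do not occur in $\fg\oplus\fg^*(1)$, and extend scalars to $\CC$.

By Lemma \ref{lem_omega} the result is a duality datum of degree $n$. Here \eqref{eq_euler} is the Euler characteristic formula, applied over a finite extension of $K$ over which the constituents of $\fg$ are absolutely irreducible. The cone $C(\rho^{\semi})$ is the product of the cone of this datum with an affine space, namely $H^1$ of the centre of $\Lie G_K$.

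Let $x$ be the point attached to $\rho$. An element $\xi\in\fg_{-1}$ centralises $x(V)$ if and only if it is fixed by $\mathcal U$, that is, if and only if it is a $\chi^{-1}$-eigenvector for $\Ad\rho$. The centre contains no such eigenvector, as $\Gamma$ acts on it through a finite quotient. So $\delta(x)=\delta(\rho)$ and $\delta(0)=\delta(\rho^{\semi})$. Now apply Theorems \ref{thm_model} and \ref{thm_cone}.
\end{proof}

\begin{cor}\label{cor_main}
We have $e(\rho)\ge w$ for every $\rho$. The rings $R^{\square}_{\rho}$ and $R^{\square}_{\rhobar}[1/p]$ have rational singularities and are regular in codimension $2w$.
\end{cor}

\begin{proof}
Elements of $\fg_{-1}$ are nilpotent. In a simple Lie algebra with dual Coxeter number $h^{\vee}$, the minimal non-zero nilpotent orbit has dimension $2h^{\vee}-2$ \cite{Wa}. So $n\delta(\rho^{\semi})\ge2w$, and $e(\rho)\ge w$ by Corollary \ref{cor_exponent}.

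An excellent local $\mathbb Q$-algebra has either of the two stated properties if and only if its completion does. For rational singularities this is because resolutions exist \cite{Te} and are preserved by regular base change. Theorems \ref{thm_model} and \ref{thm_cone} thus give the assertions for $R^{\square}_{\rho}$. The completed local rings of $R^{\square}_{\rhobar}[1/p]$ at closed points are rings of this form \cite[Lemma 3.11]{PQ}.
\end{proof}

In view of \eqref{eq_meaning}, this proves Theorem \ref{intro_main} apart from its last sentence.

\begin{examp}\label{ex_sharp}
Let $G$ be $\GL_d$ or split adjoint, and let $\theta$ be a long root in a component with dual Coxeter number $h^{\vee}$. It is a primitive character of the maximal torus. So there is a cocharacter $\mu$ for which $\theta$ is the only root with $\langle\theta,\mu\rangle=1$. Take $\rho=\mu\circ\chi$, and let $\rhobar$ be its reduction.

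Then $\fg_{-1}=\CC X_{-\theta}$. By Lemma \ref{lem_radical}, the cone is defined by a single quadric of rank $2w+2$. Hence $e(\rho)=w$, and the singular locus has codimension exactly $2w+1$ at $\rho$.
\end{examp}

\begin{cor}\label{cor_ps}
Corollary \ref{intro_ps} holds.
\end{cor}

\begin{proof}
Let $X^{\gen}=\Spec A^{\gen}$ be the scheme attached to $\rhobar^{\semi}$ in \cite{PQ}. It is of finite type over a complete noetherian local ring. The completed local rings at closed points of $X^{\gen}[1/p]$ are rings $R^{\square}_{\rho}$ \cite[Lemma 5.17]{PQ}, so $A^{\gen}[1/p]$ has rational singularities.

The ring of $G^0$-invariants is a direct summand of $A^{\gen}[1/p]$. It has rational singularities by Murayama's extension of Boutot's theorem to pure subrings of noetherian $\mathbb Q$-algebras \cite[Theorem C]{Mur}. It equals $(R^{\mathrm{ps}}_G[1/p])^{\red}$ by \cite[Corollary 7.6]{PQ}.

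The hypothesis of the second assertion says that $w\ge2$. A local complete intersection which is regular in codimension $3$ is locally factorial \cite[XI, Corollaire 3.14]{SGA2}.
\end{proof}

\section{The special fibre}\label{sec_special}

In this section we prove Theorem \ref{intro_special}. We use the following properties of strong F-regularity for F-finite noetherian rings \cite{HH1,HH2}. It is an open condition, implies normality and F-purity, and descends along faithfully flat maps. It is preserved by localisation, completion, adjunction of variables and finite extension of $k$. For Gorenstein local rings it is equivalent to F-rationality, and it lifts from the quotient by a non-zero-divisor. We enlarge $k$ whenever convenient.

\begin{lem}\label{lem_degenerate}
Let $A=k\br{x_1,\dots,x_N}/(f_1,\dots,f_s)$. Set some variables equal to zero and give the others positive integer weights. If the resulting initial forms of the $f_i$ define a strongly F-regular complete intersection of codimension $s$, then $A$ is strongly F-regular.
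\end{lem}

\begin{proof}
Let $d_i$ be the weights of the initial forms. Giving the discarded variables weights larger than all $d_i$, we may assume that none is discarded. Let $t\cdot x$ denote the weighted scaling, and put $B=k\br{x,t}/(t^{-d_i}f_i(t\cdot x))_i$. This ring is a complete intersection in which $t$ is a non-zero-divisor, and $B/tB$ is strongly F-regular. Hence so are $B$ and its completion at the prime $(x)$. The latter is isomorphic to $k(\!(t)\!)\br{x}/(f_1,\dots,f_s)$, which is faithfully flat over $A$.
\end{proof}

\subsection{Reduction to the simply connected cover}
Let $J$ be an affine $k$-group scheme of finite type on which $\Gamma$ acts through a finite quotient. Let $X_J$ be the formal scheme whose points in an artinian local $k$-algebra $A$ are the continuous $1$-cocycles of $\Gamma$ in $\ker(J(A)\to J(k))$. Denote its ring by $R_J$.

If $J$ is smooth with Lie algebra $\mathfrak j$, then obstruction theory gives a presentation
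\begin{equation}\label{eq_obstruction}
R_J=k\br{Z^1(\Gamma,\mathfrak j)^*}/(f_1,\dots,f_s),\qquad s=h^2(\Gamma,\mathfrak j).
\end{equation}
The $f_i$ have no linear terms. Their quadratic terms are the components of the second order obstruction $q:Z^1(\Gamma,\mathfrak j)\to H^2(\Gamma,\mathfrak j)$, whose polar form is $[x\cup y]$ up to sign.

Conjugation by $\rhobar$ makes $\Gamma$ act on $G^0_k$, and $R_{G^0_k}=R^{\square}_{\rhobar}/\varpi$. The action lifts to the simply connected cover $S$ of the derived group of $G^0_k$. We put $\fs=\Lie S$.

\begin{lem}\label{lem_sc}
If $R_S$ is strongly F-regular then so is $(R^{\square}_{\rhobar}/\varpi)^{\red}$.
\end{lem}

\begin{proof}
Let $Z$ be the maximal central torus of $G^0_k$, and let $\mu$ be the kernel of the central isogeny $S\times Z\to G^0_k$. Since $k$ is perfect, $Y=X_Z^{\red}$ is a formally smooth subgroup of the commutative formal group $X_Z$. So the ring $B$ of $\widetilde X=X_S\times Y$ is strongly F-regular. Put $X=X_{G^0_k}$ and $A=(R^{\square}_{\rhobar}/\varpi)^{\red}$. The map $\widetilde X\to X$ makes $B$ an $A$-algebra.

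Two cocycles have the same image in $X$ exactly when they differ by a cocycle in $\mu$. Hence $\widetilde X\times_X\widetilde X\cong N\times\widetilde X$, where $N$ is the preimage of $Y$ in $X_\mu$. The scheme $N$ is finite, since $\Gamma$ is topologically finitely generated. It follows that $B$ is finite over $A$ and that $B\otimes_AB$ is free over $B$.

The isogeny is purely inseparable on formal groups. So a power of the Frobenius endomorphism of the formal group of $G^0_k$ factors through it, equivariantly for $\Gamma$. Thus a power of the Frobenius of $X$ factors through $X_S\times X_Z$, and $\Spec B\to\Spec A$ is surjective. All fibres of the finite $A$-module $B$ therefore have the same positive dimension. As $A$ is reduced, $B$ is free over $A$, and strong F-regularity descends.
\end{proof}

\subsection{Fields of large degree}
Here no structure theory is needed. The proof is a diagonalisation in the style of Brauer's and Birch's work on forms in many variables.

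\begin{prop}\label{prop_degree}
Let $J$ be smooth of dimension $D\ge2$ with $\mathfrak j=[\mathfrak j,\mathfrak j]$. If $n\ge3D^3$ then $R_J$ is strongly F-regular.
\end{prop}

\begin{proof}
We work over $\kbar$; all choices will be defined over a finite field. Write $q:E\to W$ for the quadratic map in \eqref{eq_obstruction} and $b$ for its polar form. We may assume that $1\le s\le D$.

By duality, a non-zero $\xi\in W^*$ is an equivariant map $\mathfrak j\to\kbar(1)$. The alternating form $\xi([u,v])$ is non-zero because $\mathfrak j$ is perfect. Let $\mathfrak r$ be its radical. The induced form on $H^1(\Gamma,\mathfrak j/\mathfrak r)$ is non-degenerate, and this space has dimension at least $2n$. The image of $H^1(\Gamma,\mathfrak j)$ in it has codimension at most $h^2(\Gamma,\mathfrak r)\le D$. So $\xi\circ b$ has rank at least $2n-2D\ge5s^3$.

Consider tuples $(u_1,\dots,u_{2s})\in E^{2s}$. Those for which $q$ vanishes on the span form a cone of codimension at most $s^2(2s+1)$. Those for which the map
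\begin{equation}\label{eq_onto}
E\to W^{2s},\qquad v\mapsto(b(u_i,v))_i
\end{equation}
is not surjective satisfy $\sum_i\xi_i(b(u_i,\cdot))=0$ for some non-zero $(\xi_i)\in(W^*)^{2s}$. For fixed $(\xi_i)$ this is a linear condition of codimension at least $5s^3$. So these tuples have codimension at least $5s^3-2s^2+1>s^2(2s+1)$. We may therefore choose the $u_i$ so that $q$ vanishes on their span and \eqref{eq_onto} is surjective.

Let $w_1,\dots,w_s$ be the basis of $W$ used in \eqref{eq_obstruction}, and put $w_{s+i}=w_i$. Choose $v_1,\dots,v_{2s}$ with $b(u_i,v_j)=\delta_{ij}w_i$. The $u_i$ and $v_j$ are linearly independent. Restrict the $f_i$ to the vectors $\sum(y_ju_j+z_jv_j)$, and give $y_j$ weight $2$ and $z_j$ weight $3$. The initial form of $f_i$ is then $y_iz_i+y_{s+i}z_{s+i}$. These forms define a normal toric complete intersection, which is strongly F-regular. Now apply Lemma \ref{lem_degenerate}.
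\end{proof}

\subsection{Large primes}
If $n$ is fixed and $p$ grows, then the order of the mod $p$ cyclotomic character grows too. This allows us to deduce the next result from Theorem \ref{thm_cone}.

\begin{prop}\label{prop_prime}
Fix $\Phi$ and $n$. For all sufficiently large $p$, the ring $R_S$ is strongly F-regular for every $F$ of degree $n$ and every action of $\Gamma_F$ on $S$ through a finite quotient.
\end{prop}

\begin{proof}
\emph{Reduction to completely reducible actions.} The action is a representation $r$ of $\Gamma$ into $\Aut(S)$, which is the special fibre of a generalised reductive group. For large $p$ the map from $S$ to its adjoint group is \'etale, so $R_S=R^{\square}_r/\varpi$.

Consider the special fibre of the scheme $X^{\gen}$ attached to $r^{\semi}$. It is F-finite. By \cite[Lemma 5.17, Proposition 6.9]{PQ}, its completed local rings at points with finite residue field are the special fibres of the corresponding deformation rings, and the closure of the orbit of $r$ contains $r^{\semi}$. The locus where it is not strongly F-regular is closed. If this locus contains $r$ then it contains all conjugates of $r$, and hence $r^{\semi}$. So we may assume that the image $\Delta$ of $r$ is completely reducible in $\Aut(S)$.

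\emph{The order of $\Delta$ is prime to $p$.} The subgroup $\Delta^0$ of inner automorphisms in $\Delta$ is normal, and so is completely reducible \cite[Theorem 3.10, Section 6.3]{BMR}. For large $p$ this implies that $\fs$ is a semisimple $\Delta^0$-module \cite[Corollaire 5.5]{Se}. For large $p$ the index of $\Delta^0$ is also prime to $p$, so $\fs$ is a faithful semisimple $\Delta$-module. Thus $\Delta$ has no non-trivial normal $p$-subgroup.

In particular $r$ is tame. Let $\tau$ generate the image of inertia. If $p>\dim\fs$ then an element of order $p$ permutes the eigenspaces of $\tau$ trivially, so it commutes with $\tau$. The centraliser of $\tau$ is normal in $\Delta$, and it is abelian because $\Delta/\langle\tau\rangle$ is cyclic. Its Sylow $p$-subgroup is therefore normal in $\Delta$, and so trivial. Hence $\Delta$ has no element of order $p$.

\emph{The data modulo $p$.} Let $\Gamma'$ be the kernel of the action of $\Gamma$ on $\fs\oplus k(1)$. The group $H=\Gamma/\Gamma'$ has order prime to $p$. Put $V=H^1(\Gamma',\kbar)^*$. Duality for $\Gamma'$ gives a non-degenerate alternating tensor $\omega\in(V\otimes V)_1$, where $\chi$ now denotes the mod $p$ cyclotomic character. For $\kbar[H]$-modules the cohomology of $\Gamma$ is described by the formulas of Lemma \ref{lem_omega}.

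Discard the isotypic components of $V$ which do not occur in $\fs\oplus\fs^*(1)$. Then $\dim V$ is bounded in terms of $\Phi$ and $n$, and \eqref{eq_euler} holds. As $p$ is odd, $q$ is a non-zero multiple of the map $Q$ of Definition \ref{defi_datum}, composed with $Z^1\to H^1$.

\emph{Passage to the limit.} Suppose that there are counterexamples for an infinite sequence of primes $p_i$, with data $(H_i,V_i,\omega_i)$ and quadratic maps $Q_i$. Take ultraproducts with respect to a non-principal ultrafilter. The ultraproduct of the fields $\overline{\mathbb F}_{p_i}$ is isomorphic to $\CC$. We obtain a complex semisimple Lie algebra $\fg$, a finite dimensional space $V$, a tensor $\omega$, and an abstract group with a character $\chi$ acting on them.

Since the dimensions are bounded, \L o\'s's theorem shows that $\fg$ and $V$ are semisimple modules, that $\omega$ is a non-degenerate $\chi$-eigenvector, and that \eqref{eq_euler} holds. The image of $\chi$ is infinite, because the $i$-th cyclotomic character has order at least $(p_i-1)/n$. So the Zariski closure of the image of the group in $\Aut(\fg)\times\GL(V)\times\Gm$ is reductive and surjects onto $\Gm$. We have obtained a duality datum, whose map $Q$ is the ultraproduct of the $Q_i$.

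By Theorem \ref{thm_cone}, its cone is a complete intersection of codimension $s$ with rational singularities. By the theorem of Hara \cite{Hara} and Mehta--Srinivas \cite{MS}, there is a finitely generated ring $\Lambda\subset\CC$ containing the coefficients of $Q$, such that the cone has F-rational fibres at all closed points of $\Spec\Lambda$. After localising $\Lambda$, these fibres have codimension $s$.

The inclusion $\Lambda\subset\CC$ is induced by homomorphisms $\Lambda\to\overline{\mathbb F}_{p_i}$, defined for almost all $i$ and carrying $Q$ to $Q_i$. So almost every $Q_i$ defines a strongly F-regular complete intersection of codimension $s$. By Lemma \ref{lem_degenerate} this is a contradiction.
\end{proof}

\begin{cor}\label{cor_Freg}
Theorem \ref{intro_special}(1) holds.
\end{cor}

\begin{proof}
Since $S$ is simply connected, the Lie algebra of a maximal torus is spanned by the elements $[X_\alpha,X_{-\alpha}]$. Also $X_\alpha\in[\fs,\fs]$ if $\alpha$ is not divisible by $p$ in the weight lattice. Such divisibility occurs only for $p=2$ and long roots in type $C$. So $\fs$ is perfect when $p$ is not exceptional.

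By Lemma \ref{lem_sc}, Proposition \ref{prop_degree} then deals with all $n\ge3(\dim S)^3$. For each smaller $n$, Proposition \ref{prop_prime} deals with all but finitely many $p$. Finally, $\Qp$ has only finitely many extensions of a given degree.
\end{proof}

\subsection{Symplectic groups at $p=2$}
We finish by showing that the exceptional case has to be excluded.

\begin{prop}\label{prop_Sp}
If $p=2$, $G=\Sp_{2m}$ and $\rhobar$ is trivial, then $R^{\square}_{\rhobar}/\varpi$ is reduced but not F-pure.
\end{prop}

\begin{proof}
Put $D=\dim G_k$. The ring is reduced of dimension $(n+1)D$ by \cite[Theorems 1.1--1.3]{PQ}. The maximal pro-$2$ quotient of $\Gamma$ has $n+2$ generators and one relation $r$, which lies in the Frattini subgroup of the free pro-$2$ group. Let $(P,\fm)$ be the completed local ring of $G_k^{n+2}$ at the identity, and let $u_1,\dots,u_D$ be local parameters of $G_k$ at the identity. Then
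\[
R^{\square}_{\rhobar}/\varpi=P/(u_1\circ r,\dots,u_D\circ r),
\]
and the $u_i\circ r$ form a regular sequence. Let $\fm^{[2]}$ be the ideal generated by the squares of elements of $\fm$. By Fedder's criterion \cite{Fe}, the ring is F-pure if and only if $\prod_i(u_i\circ r)\notin\fm^{[2]}$. So it suffices to choose $u_1$ with $u_1\circ r\in\fm^{[2]}$.

Let $\phi$ be a quadratic form on $k^{2m}$ whose polar form is the symplectic form. For a point $g$ of $G_k$ put $d_g(v)=\phi(gv)-\phi(v)$. This quadratic form has zero polar form, so it is additive in $v$. Moreover $d_{gh}(v)=d_g(hv)+d_h(v)$. Fix $v\ne0$ in $k^{2m}$ and put $u_1(g)=d_g(v)$. Its differential $X\mapsto\langle Xv,v\rangle$ is non-zero on $\Lie G_k$, as one sees from $X=\langle\,\cdot\,,v'\rangle v'$ with $\langle v,v'\rangle\ne0$. So $u_1$ is a local parameter.

Let $A=P/\fm^{[2]}$, and let $g,h\in G(A)$ reduce to the identity. The coordinates of $hv-v$ have square zero, so $d_g(hv)=d_g(v)$. Thus $u_1$ is a homomorphism from $\ker(G(A)\to G(k))$ to the additive group of $A$. That group has exponent $2$, so $u_1$ kills every value of $r$. In other words, $u_1\circ r\in\fm^{[2]}$.
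\end{proof}

\end{document}
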